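# Exact measures of singular matrices and the dimension of Dirichlet-improvable matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hausdorff and packing measures of the set of singular $m\times n$ matrices, $(m,n)\ne(1,1)$, for every gauge function. Each measure is either zero or not σ-finite, according to an explicit criterion. In particular, the Hausdorff measure in the critical dimension $\delta=mn(1-\frac1{m+n})$ is infinite. This solves a problem of Das, Fishman, Simmons and Urbański and disproves the answer they conjectured. For $m+n\ge5$ we also show that the Hausdorff and packing dimensions of the $\varepsilon$-Dirichlet-improvable matrices exceed $\delta$ by an amount of exact order $\varepsilon$.

## 1. Introduction

Fix $m,n\ge1$ with $d=m+n\ge3$, and put
$$\gamma=mn/d,\qquad \delta=mn-\gamma .$$
Let $\mathrm{DI}(\varepsilon)$ be the set of real $m\times n$ matrices $A$ such that, for all large $Q$, the system
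$$\|Aq+p\|_\infty^m\le \varepsilon/Q,\qquad 0<\|q\|_\infty^n\le Q$$
has an integer solution. The set of *singular* matrices is $\mathrm{Sing}=\bigcap_{\varepsilon>0}\mathrm{DI}(\varepsilon)$.

### Previous results

The equality $\dim_H\mathrm{Sing}=\delta$ is due to Cheung [4] for $(m,n)=(2,1)$ and to Cheung and Chevallier [5] for $n=1$. Kadyrov, Kleinbock, Lindenstrauss and Margulis [9] proved the general upper bound. Das, Fishman, Simmons and Urbański [6] then proved
$$\dim_H\mathrm{Sing}=\dim_P\mathrm{Sing}=\delta .\tag{1.1}$$
They posed the following two problems.

**Exact measure** ([6], subsection "Exact Hausdorff and packing dimensions"). Is there a gauge function for which $\mathrm{Sing}$ has positive finite Hausdorff, or packing, measure? They suggest the conjecture $\mathcal H^\delta(\mathrm{Sing})=0$ and $\mathcal P^\delta(\mathrm{Sing})=\infty$. Invariance under rational translations gives a soft zero–infinity law (compare [2]). It decides neither which value occurs nor whether the measure is σ-finite. I know of no earlier determination of the critical Hausdorff measure, even for singular pairs.

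**Dependence on $\varepsilon$** ([6, Question 5.5]). How do the Hausdorff and packing dimensions of $\mathrm{DI}(\varepsilon)$ depend on $\varepsilon$? The best results concern Hausdorff dimension with $n=1$. There $\dim_H\mathrm{DI}(\varepsilon)-\delta$ has order $\sqrt\varepsilon$ for $m=2$, by [5], and order $\varepsilon$ for $m\ge3$, by recent work of Yang and Zhu [14]. The latter paper also treats weights, and lists the matrix problem as open.

### New results

A *gauge* is a nondecreasing function $f:(0,\infty)\to(0,\infty)$ with $f(0+)=0$. No further regularity is assumed. We write $\mathcal H^f$ for Hausdorff measure and $\mathcal P^f$ for packing measure, the latter defined from sums $\sum f(2\rho_i)$ over disjoint balls of radii $\rho_i$ centred in the set.

**Theorem 1.** *Let $m+n\ge3$, let $f$ be a gauge, and let $U$ be a nonempty open set of matrices.*

*(a) If $\limsup_{\rho\to0}\frac{\log f(\rho)}{\log\rho}>\delta$, then $\mathcal H^f(\mathrm{Sing})=0$. Otherwise $\mathrm{Sing}\cap U$ is not σ-finite for $\mathcal H^f$.*

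*(b) If $\liminf_{\rho\to0}\frac{\log f(\rho)}{\log\rho}>\delta$, then $\mathcal P^f(\mathrm{Sing})=0$. Otherwise $\mathrm{Sing}\cap U$ is not σ-finite for $\mathcal P^f$.*

Thus no exact gauge exists, and $\mathcal H^\delta(\mathrm{Sing})=\mathcal P^\delta(\mathrm{Sing})=\infty$. The Hausdorff half of the conjecture is false and the packing half is true.

**Theorem 2.** *There are $c,C>0$, depending only on $m,n$, such that for all small $\varepsilon>0$:*

*(a) $\dim_H\mathrm{DI}(\varepsilon)\ge\delta+c\varepsilon$ if $m+n\ge3$;*

*(b) $\dim_P\mathrm{DI}(\varepsilon)\le\delta+C\varepsilon$ if $m+n\ge5$.*

This gives the sharp order of both dimensions for all but five shapes $(m,n)$. Some restriction in (b) is necessary, as the case $(2,1)$ shows. I do not determine the order when $m+n\le4$. For Hausdorff dimension, the shapes left open are $(1,2)$, $(1,3)$ and $(2,2)$.

### Method

The main idea comes from Allen and Bárány's work on shrinking targets [1]. A Cantor construction with prescribed hitting times loses a constant factor at each hit. They choose each hitting time at random from a long window, and arrange that different choices give disjoint sets. Averaging over the times then gains more than is lost.

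We apply this to the times at which one short lattice vector is replaced by the next. Each replacement costs a factor of order $\varepsilon$, and a window of length $C/\varepsilon$ repays it. For $n=1$, variable return times also underlie the dimension bounds of [5, 14].

The proof of Theorem 2(b) sums over the same kind of times. Between them it uses height functions in the tradition of [7, 9]. The use of linear functionals in the different parabolic regions of the cusp is related to Mor's method [12].

## 2. Notation and standard tools

Logarithms are to base 2. Vectors carry the Euclidean norm and matrices the operator norm. Implied constants, and constants called $c$ or $C$, depend only on $m,n$ and on constants or bounded sets fixed earlier. The parameter $r>0$ is always sufficiently small.

Let $G=\mathrm{SL}_d(\mathbb R)$ and $K=\mathrm{SO}(d)$. Let $X=X_d$ be the space of unimodular lattices, with invariant probability measure $\mu$. Write $v=(v_+,v_-)\in\mathbb R^m\times\mathbb R^n$, and set
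$$g_t=\begin{pmatrix}2^{nt/d}I_m&0\\0&2^{-mt/d}I_n\end{pmatrix},\qquad u_A=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix},\qquad\text{so that}\quad g_tu_Ag_{-t}=u_{2^tA}.$$
For $x\in X$ with successive minima $\lambda_i=\lambda_i(x)$, put
$$\ell_i=\log\lambda_i,\qquad y_k=\ell_{k+1}-\ell_k,\qquad F(x)=\prod_{i<j}(\lambda_j/\lambda_i)^{1/2}.$$
We use $F$ in dimension $d-1$ as well. A *cell* is a subset of $X$ defined by prescribing $\lfloor y_1\rfloor,\dots,\lfloor y_{d-1}\rfloor$.

Let $E(r)=\{A:\lambda_1(g_tu_A\mathbb Z^d)\le r\text{ for all large }t\}$. The substitution $Q=\varepsilon^{n/d}2^{\gamma t}$ gives Dani's correspondence
$$E(\varepsilon^{1/d})\subset \mathrm{DI}(\varepsilon)\subset E(\sqrt d\,\varepsilon^{1/d}).\tag{2.1}$$

We use four classical facts.

**(T1) Reduction theory** [3, 13]. We have $\prod\lambda_i\asymp1$, and the dual lattice satisfies $\lambda_i(x^*)\asymp\lambda_{d+1-i}(x)^{-1}$. There is a basis $(b_i)$ of $x$ with $|\sum c_ib_i|\asymp\max|c_i|\lambda_i$. The formula for Haar measure on a Siegel set gives $\int_{\text{cell}}F^2\,d\mu\ll1$ for every cell.

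**(T2) Mean values** (Siegel, Weil; see [13]). The $\mu$-mean number of linearly independent pairs $v,v'\in x$ with $|v|\le a$ and $|v'|\le b$ is $C(ab)^d$. The mean number of orthogonal primitive pairs $v\in x$, $v'\in x^*$ with $|v|\le a$ and $|v'|\le b$ is $C'(ab)^{d-1}$. The second formula follows by unfolding over $v'$ and applying Siegel's formula in $x\cap v'^\perp$, which has covolume $|v'|$.

**(T3) Exponential mixing** [10, §2.4]. Let $k\ge2$ and let $(a_T)$ be a nontrivial positive diagonal one-parameter subgroup of $\mathrm{SL}_k(\mathbb R)$. There are $c>0$ and $q\in\mathbb N$ such that, for $f_1,f_2\in C_c^\infty(X_k)$ and $T\ge0$,
$$\Big|\int f_1\cdot(f_2\circ a_T)-\int f_1\int f_2\Big|\ll2^{-cT}\|f_1\|_{C^q}\|f_2\|_{C^q}.$$
Derivatives are taken along the group action.

**(T4) Spherical integrals** (Kostant, Harish-Chandra; see [8, 11]). Define $H(g)\in\mathbb R^d$ by $H_1+\dots+H_j=\log|ge_1\wedge\dots\wedge ge_j|$, and put $\varpi_i=i-\frac{d+1}2$. For $k\in K$, the vector $H(g_{-t}k)$ lies in the convex hull of the permutations of $H(g_{-t})$. Moreover, for $t\ge1$,
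$$\int_K2^{\langle\varpi,H(g_{-t}k)\rangle}dk\ll t^C2^{-mnt/2}.$$

We also need two elementary estimates.

*Multiplicity.* If $O\subset G$ is bounded, each fibre of the map $O\ni h\mapsto hx$ has $\ll F(x)^2$ points. Indeed, an element of $O^{-1}O$ fixing $x$ has integer entries $c_{ij}\ll\lambda_j/\lambda_i$ in the basis of (T1). Hence, for $\phi\ge0$,
$$\int_O\phi(hx)\,dh\ll F(x)^2\int_{Ox}\phi\,d\mu.\tag{2.2}$$

*Thickening* (Margulis). For every bounded set $\mathcal B$ of matrices there is a bounded open bi-$K$-invariant set $O\subset G$ such that, for $\phi\ge0$ on $G$ and $t\ge0$,
$$\int_{\mathcal B}\phi(g_tu_A)\,dA\ll\int_O\phi^+(g_th)\,dh,\qquad \phi^+(g):=\sup_{h\in O}\phi(hg).\tag{2.3}$$
To see this, integrate over $h=pu_A$, with $p$ in a bounded neighbourhood of the identity in the block lower triangular group. The conjugates $g_tpg_{-t}$ stay bounded.

## 3. A measure with random replacement times

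### 3.1. Reaching a small target

In $\mathrm{SL}_{d-1}(\mathbb R)$ consider
$$a_T=\mathrm{diag}\big(2^{nT/d}I_{m-1},\ 2^{(n-m)T/d},\ 2^{-mT/d}I_{n-1}\big).$$
This flow is nontrivial because $d\ge3$. Its expanding subgroup $N$ consists of the block upper unipotent matrices with these block sizes. Empty blocks are omitted.

**Lemma 3.** *Fix bounded identity neighbourhoods $N_0\subset N$ and $O\subset\mathrm{SL}_{d-1}(\mathbb R)$. If $\Gamma,\Gamma'\in X_{d-1}$ and $T\ge C\log(2F(\Gamma)F(\Gamma'))$, then the set $\{h\in N_0:a_Th\Gamma\in O\Gamma'\}$ has Haar measure $\gg F(\Gamma')^{-2}$.*

*Proof.* Choose a small identity neighbourhood $P_0$ in the block lower triangular group, and an identity neighbourhood $O_1\subset P_0N_0$, such that $a_TP_0^{-1}a_{-T}O_1\subset O$ for all $T\ge0$.

Let $\varphi$ be a smooth probability density supported in $O_1$. Let $f_\Gamma$ be the density of its image under $g\mapsto g\Gamma$. The multiplicity bound gives $\|f_\Gamma\|_{C^q}\ll F(\Gamma)^2$. For the stated $T$, (T3) therefore gives
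$$\int\varphi(g)f_{\Gamma'}(a_Tg\Gamma)\,dg\ge\tfrac12 .$$
Since $f_{\Gamma'}\ll F(\Gamma')^2\mathbf 1_{O_1\Gamma'}$, the set of $g\in O_1$ with $a_Tg\Gamma\in O_1\Gamma'$ has measure $\gg F(\Gamma')^{-2}$. Write such a $g$ as $ph\in P_0N_0$. Then $a_Th\Gamma\in O\Gamma'$, and Fubini's theorem finishes the proof. ∎

### 3.2. Replacing the short vector

Call $(x,v)$ an *$r$-state* if $v\in x$ is primitive and
$$v_+=0,\qquad r/4\le|v|\le r,\qquad\lambda_1(x)\ge r^2.$$
For such a state, define the shells
$$S_T=\Big\{Y:\ \|Y\|\le1,\ \ \tfrac12\le2^{nT/d}\,\frac{|Yv_-|}{|v|}\le2\Big\}.$$
They have two immediate properties:
$$|g_tu_Yv|\le3r\qquad(Y\in S_T,\ 0\le t\le T),\tag{3.1}$$
$$\mathrm{dist}(S_T,S_{T'})\ge\tfrac14\,2^{-nT/d}\ge2^{-T}\qquad(T'\ge T+3d,\ T\ge2d).\tag{3.2}$$

**Lemma 4.** *Let $(x,v)$ be an $r$-state, let $r/2\le r'\le r$, and let $T\ge C\log(1/r)$. There is a finite set $\mathcal Y_T$ of at least $c_0r^d2^{\delta T}$ matrices, with $c_0=c_0(m,n)>0$, such that:*

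1. *the closed balls $B(Y,2^{-T})$, $Y\in\mathcal Y_T$, lie in $S_T$ and have mutual distances at least $2^{-T}$;*
2. *each lattice $g_Tu_Yx$, $Y\in\mathcal Y_T$, contains a vector making it an $r'$-state.*

*Proof.* An orthogonal change of the last $n$ coordinates lets us assume $v=le_d$ with $l=|v|$. Consider matrices
$$Y=\begin{pmatrix}Y_1&\alpha b\\Y_2&\alpha\end{pmatrix},\qquad\alpha=2^{-nT/d}\beta,\quad1\le\beta\le1.1,\quad\|Y_1\|,|Y_2|,|b|\le0.1,$$
where $Y_1$ is $(m-1)\times(n-1)$. Put
$$\tilde v=g_Tu_Yv=l\,(\beta b,\ \beta,\ 0,\ 2^{-mT/d}).$$
Then $l\le|\tilde v|\le2l$. The projection $\pi$ along $\tilde v$ onto $\{z_m=0\}$ has norm at most 3.

*The quotient lattice.* Write $z=(z',z_m,z'',z_d)\in\mathbb R^{m-1}\times\mathbb R\times\mathbb R^{n-1}\times\mathbb R$. Subtracting a suitable multiple of $u_Ye_d$ from $u_Yz$ leaves
$$\big(z'-bz_m+(Y_1-bY_2)z'',\ \ 0,\ \ z'',\ \ -(z_m+Y_2z'')/\alpha\big).$$
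Let $\bar x$ be the projection of $x$ to the first $d-1$ coordinates. Applying $g_T$ gives
$$\pi(g_Tu_Yx)=J(a_Th\bar x),\qquad h=\begin{pmatrix}I&-b&Y_1-bY_2\\0&1&Y_2\\0&0&I\end{pmatrix},\tag{3.3}$$
where $J(z',z_m,z'')=(z',0,z'',-z_m/\beta)$. As $(b,Y_1,Y_2)$ varies, $h$ ranges over a fixed identity neighbourhood of $N$, and Lebesgue measure corresponds to Haar measure.

The lattice $\Gamma=l^{1/(d-1)}\bar x$ is unimodular. Every rank-two sublattice of $x$ has covolume $\gg r^4$, so $\lambda_1(\bar x)\gg r^3$. Hence $F(\Gamma)\ll r^{-C}$.

*The target.* Put $\omega=l^{1/(d-1)}r'/2$. Let $\Gamma'\in X_{d-1}$ be generated by $\omega e_m$ and the vectors $\omega^{-1/(d-2)}e_i$, $i\ne m$. Then $F(\Gamma')^{-2}=\omega^{d-1}\asymp r^d$.

Call $Y$ *good* if $a_Th\Gamma=o\Gamma'$ for some $o$ with $\|o-I\|<0.1$. The volume element of the last column of $Y$ is $2^{-\gamma T}\beta^{m-1}d\beta\,db$. By Lemma 3, the good matrices have measure $\gg r^d2^{-\gamma T}$.

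*The new vector.* For good $Y$, the lattice $a_Th\bar x$ has first minimum $\gg r$ and contains the primitive vector $\bar w=\frac{r'}2oe_m$. By (3.3), $\lambda_1(g_Tu_Yx)\gg r$, and $g_Tu_Yx$ contains a primitive vector $w=J\bar w+\vartheta\tilde v$ with $|\vartheta|\le\frac12$. Since $T$ is large,
$$r'/4\le|w_-|\le r',\qquad|w_+|\le2.05\,r'.$$
Choose $Z$ with $Zw_-=-w_+$ and $\|Z\|\le9$, and put $Y'=Y+2^{-T}Z$. The lattice $g_Tu_{Y'}x=u_Zg_Tu_Yx$ has first minimum $\gg r$ and contains the primitive vector $(0,w_-)$. It is therefore an $r'$-state.

Finally, take a maximal $30\cdot2^{-T}$-separated set of good matrices. It has $\gg r^d2^{-\gamma T}2^{mnT}=r^d2^{\delta T}$ elements. Let $\mathcal Y_T$ consist of the corresponding matrices $Y'$. Every point of $B(Y',2^{-T})$ is within $10\cdot2^{-T}$ of $Y$. Since $\|Y\|\le\frac14$ and $2^{nT/d}|Yv_-|/|v|\in[1,1.2]$, property 1 follows. ∎

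### 3.3. Averaging over the times

Let $r_0\ge r_1\ge\cdots$ satisfy $r_{j+1}\ge r_j/2$, with $r_0$ small. Put
$$M_j=\frac{12d}{c_0}\,r_j^{-d},\qquad W_j=3d\,\mathbb Z\cap[M_j,2M_j].$$
Then $\#W_j\ge M_j/(6d)$, and every $T\in W_j$ is large enough for Lemma 4.

We build a tree. A node of level $j$ is a pair $(A,t)$ together with a vector making $g_tu_A\mathbb Z^d$ an $r_j$-state. Its ball is $B(A,2^{-t})$. The root is $(0,t_0)$, where $2^{-mt_0/d}=r_0$, with vector $r_0e_d$. The children of a level-$j$ node are
$$(A+2^{-t}Y,\ t+T),\qquad T\in W_j,\quad Y\in\mathcal Y_T,$$
where Lemma 4 is applied with $(r,r')=(r_j,r_{j+1})$.

The balls are nested and define a compact limit set $\mathcal C$. Each $A\in\mathcal C$ determines node times $t_0<t_1<\cdots$. By (3.1),
$$\lambda_1(g_tu_A\mathbb Z^d)\le3r_j\qquad(t_j\le t\le t_{j+1}).\tag{3.4}$$

Define a probability measure $\nu$ on $\mathcal C$ as follows. At each node, choose $T$ uniformly from $W_j$, and then choose $Y$ uniformly from $\mathcal Y_T$. A child of duration $T$ has conditional probability at most
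$$\frac{6d}{M_j}\cdot\frac{2^{-\delta T}}{c_0r_j^d}=\frac12\,2^{-\delta T}.$$
The factor $\frac12$ is the gain from averaging. Thus the level-$j$ ball containing $A$ has mass at most $2^{-j-\delta(t_j-t_0)}$.

By Lemma 4 and (3.2), every point of $\mathcal C$ outside that ball is at distance at least $2^{-t_j}$ from $A$. Consequently, for $2^{-t_{j+1}}\le\rho<2^{-t_j}$,
$$\nu(B(A,\rho))\le2^{\delta t_0+2\delta M_j-j}\rho^\delta,\qquad j\le\log(1/\rho)\le t_0+2(j+1)M_j.\tag{3.5}$$

**Proof of Theorem 2(a).** Take $r_j=r$ for all $j$, so that $M_j=M\asymp r^{-d}$. Then $\mathcal C\subset E(3r)$ by (3.4). By (3.5), $\nu(B(A,\rho))\le C(r)\rho^{\delta+1/(2M)}$. The mass distribution principle gives $\dim_HE(3r)\ge\delta+cr^d$. Now apply (2.1). ∎

**Proposition 5.** *Let $e(\rho)\ge0$ tend to $0$ as $\rho\to0$. There is a probability measure $\nu$ on a compact set $\mathcal C\subset\mathrm{Sing}$ such that $\nu(B(A,\rho))\le\rho^{\delta+e(\rho)}$ for all small $\rho$ and all $A\in\mathcal C$.*

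*Proof.* Put $e_j=\sup_{\rho\le2^{-j}}e(\rho)$, which tends to $0$. Let $r_j\to0$ so slowly that $M_j=o(j)$ and $M_je_j\to0$. Then $\mathcal C\subset\mathrm{Sing}$ by (3.4).

In (3.5), $j\to\infty$ uniformly as $\rho\to0$. For large $j$ we have $\nu(B(A,\rho))\le2^{-j/2}\rho^\delta$, while
$$e(\rho)\log(1/\rho)\le e_j\big(t_0+2(j+1)M_j\big)\le j/2.\qquad∎$$

## 4. Proof of Theorem 1

*The zero cases.* In (a), there are $s>\delta$ and $\rho_i\to0$ with $f(\rho_i)\le\rho_i^s$. Fix $s'\in(\delta,s)$. By (1.1), $\mathrm{Sing}$ is a countable union of bounded sets of upper box dimension less than $s'$. For large $i$, such a set is covered by at most $\rho_i^{-s'}$ sets of diameter at most $\rho_i$. Its $\mathcal H^f$-measure is therefore zero.

In (b), $f(\rho)\le\rho^s$ for some $s>\delta$ and all small $\rho$. Hence $\mathcal P^f(\mathrm{Sing})\le\mathcal P^s(\mathrm{Sing})=0$.

*The remaining case of (a).* Apply Proposition 5 with
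$$e(\rho)=\max\Big(0,\frac{\log f(\rho)}{\log\rho}-\delta\Big)+|\log\rho|^{-1/2}.\tag{4.1}$$
Then $b(\rho):=\sup_{A\in\mathcal C}\nu(B(A,\rho))=o(f(\rho))$. By the mass distribution principle, every set of positive outer $\nu$-measure has infinite $\mathcal H^f$-measure.

*The remaining case of (b).* Choose $\rho_i\to0$ realizing the lower limit. Define $e$ by (4.1) on this sequence and by $0$ elsewhere. Proposition 5 now gives $b(\rho_i)=o(f(\rho_i))$.

Let $B\subset\mathcal C$ have outer measure $\nu^*(B)>0$. A maximal subset of $B$ with mutual distances greater than $\rho_i$ has at least $\nu^*(B)/b(\rho_i)$ points. The balls of radius $\rho_i/2$ about these points are disjoint, so $B$ has infinite packing premeasure. Every countable decomposition of $B$ has a piece of positive outer measure. Hence $\mathcal P^f(B)=\infty$.

In both cases, no set of positive $\nu$-measure is σ-finite. Finally, $\mathrm{Sing}$ is invariant under rational translations, since these replace $u_A\mathbb Z^d$ by a commensurable lattice. Some rational translate of $\nu$ gives $U$ positive mass. ∎

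## 5. Proof of Theorem 2(b)

From now on $d\ge5$.

For $A$ uniformly distributed in $[0,1)^{mn}$ and integers $t\ge0$, put
$$A_t=2^{-t}\lfloor2^tA\rfloor,\qquad x_t=g_tu_{A_t}x.$$
This is a Markov chain with bounded steps: $x_{t+1}=u_ag_1x_t$, where $a$ is uniform in $\{0,1\}^{mn}$. Also, $g_tu_{A_t}$ and $g_tu_A$ differ by a bounded left factor.

Let $\mathfrak t$ be the first time at which $\lambda_1(x_t)>r$. We shall prove that, for some $\kappa\ll r^d$ and every $x\in X$,
$$\mathbb P_x(\mathfrak t>N)\le C(x,r)\,2^{-(\gamma-\kappa)N}\qquad(N\ge0).\tag{5.1}$$

This suffices. The event $\{\mathfrak t>N\}$ is a union of dyadic cubes of side $2^{-N}$, so (5.1) shows that $\{\mathfrak t=\infty\}$ has upper box dimension at most $\delta+\kappa$. The set $E(r/C)$ is covered by countably many similar copies of such sets, with starting lattices $x=g_tu_B\mathbb Z^d$, $B\in2^{-t}\mathbb Z^{mn}$. Theorem 2(b) then follows from (2.1).

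To prove (5.1), we show that the chain leaves the complement of two "tubes" at a rate strictly faster than $\gamma$. We then sum over the durations of the visits to the tubes.

### 5.1. Contraction outside two tubes

Put
$$\xi^\pm=\varpi\pm\tfrac12(e_d-e_{d-1}),\qquad F_\pm=2^{\langle\xi^\pm,\ell\rangle}=F\cdot2^{\pm y_{d-1}/2}.$$
Both vectors $\xi^\pm$ have nondecreasing coordinates with sum zero. We have $1\le F_-\le F_+$ and $F_+F_-=F^2$. For a constant $R$, define
$$\mathcal T_1=\{y_k\le R\text{ for all }k\ne1\},\qquad\mathcal T_2=\{y_k\le R\text{ for all }k\ne d-1\}.$$

**Lemma 6.** *There are $R,c>0$ such that, for all $x$ and $N\ge0$,*
$$\mathbb E_x\big[F_\pm(x_N);\ x_0,\dots,x_{N-1}\notin\mathcal T_1\cup\mathcal T_2\big]\ll2^{-(\gamma+c)N}F_\pm(x).$$

*Proof.* **Step 1: choice of scale.** Let $\eta>0$ be small. Choose large integers $t_1<\dots<t_d$ such that the intervals $(\eta t_i,2t_i]$ are disjoint, and put $R=2t_d$. The constants in Steps 2 and 3 do not depend on these choices.

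Let $x$ lie outside both tubes. For some $t=t(x)\in\{t_1,\dots,t_d\}$, none of the $d-1$ gaps $y_k(x)$ lies in $(\eta t,2t]$. The set $S=\{k:y_k(x)>2t\}$ is contained in neither $\{1\}$ nor $\{d-1\}$. Cut $\{1,\dots,d\}$ into blocks after each $k\in S$. Let $\zeta$ be obtained by averaging $\xi^\mp$ over each block.

**Step 2: an integral estimate.** Take $O$ as in (2.3) and put $\mathcal Z=Kg_tOx$. Let $V_k(z)$ be the span of vectors realizing the first $k$ minima of $z$. For $h\in O$, the condition number of $g_th$ is less than $2^{2t}$. Hence for $k\in S$ the space $V_k$ is well defined on $\mathcal Z$, and $V_k(g_thx)=g_thV_k(x)$.

For $z\in\mathcal Z$, choose $k_z\in K$ whose first $k$ columns span $V_k(z)$ for every $k\in S$. The covolume of $z\cap V_k(z)$ is comparable to $\lambda_1(z)\cdots\lambda_k(z)$. Since $\zeta$ is constant on blocks, it follows that
$$\langle\zeta,H(g_{-t}k_z)\rangle=\langle\zeta,\ell(x)-\ell(z)\rangle+O(1)\qquad(z\in g_tOx).$$
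Apply (2.3) and (2.2), insert this identity, enlarge the domain to $\mathcal Z$, and average over $K$. With $I=\int_K2^{\langle\zeta,H(g_{-t}k)\rangle}dk$, we obtain
$$\mathbb E_xF_\pm(x_t)\ll F(x)^2\int_{g_tOx}F_\pm\,d\mu\ll F_\pm(x)\,I\int_{\mathcal Z}2^{-\langle\xi^\mp-\zeta,\ \ell(z)-\ell(x)\rangle}F(z)^2\,d\mu(z).$$

Chebyshev's sum inequality in each block gives $\langle\xi^\mp-\zeta,\ell(z)\rangle\ge0$. The gaps of $x$ within blocks are at most $\eta t$, so $\langle\xi^\mp-\zeta,\ell(x)\rangle\le C\eta t$. The set $\mathcal Z$ meets $\ll t^{d-1}$ cells. By (T1),
$$\mathbb E_xF_\pm(x_t)\ll t^{d-1}2^{C\eta t}\,I\,F_\pm(x).\tag{5.2}$$

**Step 3: the size of $I$.** By (T4),
$$I\ll t^C2^{-mnt/2}\max_{\#J=n}2^{\,t\sum_{i\in J}(\zeta_i-\varpi_i)}.$$
Fix $J\subset\{1,\dots,d\}$ of size $n$. Give a block $B$ the type $(m_B,n_B)=(\#(B\setminus J),\#(B\cap J))$. The sum over $B\cap J$ of the block average of $\varpi$ minus $\varpi_i$ is at most $m_Bn_B/2$. Thus
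$$I\ll t^C\max_J2^{-t(\chi-\Delta)/2},\qquad\chi=\sum_{B\ne B'}m_Bn_{B'}.$$
Here $\Delta=0$ if $d-1\notin S$. Otherwise $\Delta\le1$ is the absolute difference of the proportions $n_B/\#B$ in the last two blocks.

We claim that $\chi-\Delta>2\gamma$. Note that $2\gamma<2\min(m,n)$ and $2\gamma\le d/2<d-2$. Merging blocks does not increase $\chi$.

If $d-1\notin S$, merge into two blocks, each of size at least 2. Then $\chi\ge m_1n_2+m_2n_1$. This is at least $2\min(m,n)$ if one of the four numbers vanishes, and at least $d-2$ otherwise.

If $d-1\in S$, the last block is a singleton and there are at least three blocks. The claim is symmetric in $m$ and $n$, so assume the last block has type $(1,0)$. Let the preceding block have type $(m_1,n_1)$, and merge the others into one of type $(m_0,n_0)$. Then
$$\chi\ge n+m_1n_0+m_0n_1,\qquad\Delta=n_1/(m_1+n_1).$$
There are four cases.

- If $n_1=0$, then $\chi-\Delta\ge2n$.
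- If $n_0,n_1\ge1$, then $\chi-\Delta\ge d-2$.
- If $n_0=0$ and $m_0\ge2$, then $\chi-\Delta\ge3n-1\ge2n$.
- If $n_0=0$ and $m_0=1$, then $\chi-\Delta\ge2n-\frac n{d-2}>2n-\frac{2n^2}d=2\gamma$.

This proves the claim. Hence $I\ll t^C2^{-(\gamma+3c)t}$ for some $c>0$.

**Step 4: iteration.** Choose $\eta$ small and then $t_1$ large. By (5.2), for $x$ outside the tubes,
$$\mathbb E_xF_\pm(x_{t(x)})\le2^{-(\gamma+c)t(x)}F_\pm(x).$$
Put $T_0=0$ and $T_{i+1}=T_i+t(x_{T_i})$. Stop when $T_i\ge N$ or $x_{T_i}$ lies in a tube. The stopped sequence $2^{(\gamma+c)T_i}F_\pm(x_{T_i})$ is a supermartingale. On the event in the lemma it stops in $[N,N+t_d)$, where $F_\pm$ is comparable to $F_\pm(x_N)$. ∎

From now on $R$ is fixed.

### 5.2. Markers

A *marker* of type 1 is a primitive vector of $x$. A marker of type 2 is a primitive vector of $x^*$, on which $G$ acts by inverse transpose. For either type write $v_t=g_tu_{A_t}v$.

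Put $s_1=m$ and $s_2=n$. On markers of type $j$, the flow $g_t$ expands $s_j$ coordinates by $2^{\gamma t/s_j}$ and contracts the others by $2^{-\gamma t/(d-s_j)}$. For Haar-random $k\in K$, $t\ge0$ and $a>0$, it follows that
$$\mathbb P(|g_tkv|\le a|v|)\ll2^{-\gamma t}a^{s_j},\qquad\mathbb P(|g_{-t}kv|\le a|v|)\ll2^{-\gamma t}a^{d-s_j}.\tag{5.3}$$

Set
$$D=r^{-d},\qquad\theta_1=r,\qquad\theta_2=C_0r^{d-1},\qquad w_1=D,\qquad w_2=D^{d/2}.$$
By (T1), we can fix $C_0$ so that a shortest type-$j$ marker $v$ of a lattice $x\in\mathcal T_j$ satisfies
$$F(x)^2\asymp|v|^{-d},\qquad\text{and}\qquad|v|\le\theta_j\ \text{ if }\lambda_1(x)\le r.\tag{5.4}$$

For $\phi\ge0$ on $X$, let $[\phi]$ be the sum over all cells of the supremum of $\phi$ on the cell. Then $\sup\phi\le[\phi]$ and $\int\phi F^2d\mu\ll[\phi]$.

**Lemma 7.** *Fix $C\ge1$. Let $N_j(x)$ be the number of type-$j$ markers of length at most $C\theta_j$. Then*
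$$\Big[\frac{N_1\mathbf 1_{\lambda_2(x)\le C\theta_1}}{F_-}\Big]\ll\frac1{w_1},\qquad\Big[\frac{N_2}{F_+}\Big]\ll\frac1{w_2},\qquad\Big[\frac{N_2\mathbf 1_{\lambda_2(x^*)\le C\theta_2}}{F_-}\Big]\ll\frac1{w_2}.$$

*Proof.* Put $c_{ik}=\min(i,k)(d-\max(i,k))$ and
$$\Lambda_k=\sum_ic_{ik}y_i=\sum_{a\le k<b}(\ell_b-\ell_a)=-d(\ell_1+\dots+\ell_k)+O(1).$$
Suppose exactly $k\ge1$ minima of $x$ are at most $C\theta_1$. Then $k<d$, and (T1) gives
$$N_1\ll2^{(\Lambda_k-U)/d},\qquad\Lambda_k\ge U-O(1),\qquad\text{where }2^U=D^k.$$
If exactly $k\ge1$ minima of $x^*$ are at most $C\theta_2$, the same holds for $N_2$, with $\Lambda_{d-k}$ and $2^U=D^{k(d-1)}$.

Write $\log F_\pm=\sum a_i^\pm y_i$. Here $a_i^\pm=i(d-i)/2$ for $i\le d-2$, and $a_{d-1}^\pm=(d-1\pm1)/2$. Suppose that $p>1/d$ and $a_i\ge pc_{ik}$ for all $i$, with equality for at most one $i$. Then
$$\sum_{y\in\mathbb Z_{\ge0}^{d-1},\ \Lambda_k\ge U-O(1)}2^{(\Lambda_k-U)/d-\sum a_iy_i}\ll2^{-pU}.$$
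Indeed, the summand equals $2^{-pU}2^{-(p-1/d)(\Lambda_k-U)}2^{-\sum(a_i-pc_{ik})y_i}$. Sum first over the exceptional coordinate, if there is one. All the sums are then geometric.

Since $d\ge5$, the hypothesis holds in each of the following cases.

- For $N_1$ with $k=2$, use $a^-$ and $p=\frac12$. The bound is $D^{-1}$.
- For $N_2$ with $k=1$, use $a^+$ and $p=\frac d{2(d-1)}$. The bound is $D^{-d/2}$.
- For larger $k$, use $a^-$ and $p=\frac13$. This is allowed because $a_i^-\ge\frac38i(d-i)$ and $c_{ik}\le i(d-i)$. The bounds are $D^{-k/3}\le D^{-1}$ for $N_1$ with $k\ge3$, and $D^{-k(d-1)/3}\le D^{-d/2}$ for $N_2$ with $k\ge2$.

Together with $F_-\le F_+$, these prove the lemma. ∎

### 5.3. Excursions and their weights

Let $\alpha$ be the first time $t\ge0$ at which the chain lies in a tube. If $\alpha<\mathfrak t$, choose $j$ with $x_\alpha\in\mathcal T_j$. Let $v'$ be the type-$j$ marker that is shortest at time $\alpha$, with ties broken by a fixed rule. By (5.4), $|v'_\alpha|\le\theta_j$. For a large constant $L$, put
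$$\tau=\min\{t>\alpha:|v'_t|>L\theta_j\}.$$
If $\alpha\ge\mathfrak t$, or if there is no such time, put $\tau=\infty$.

Call $(x,v)$ an *exit state* of type $i$ if $\lambda_1(x)\le r$, the marker $v$ has type $i$, $\theta_i<|v|\le L'\theta_i$, and the following holds for every $A\in[0,1)^{mn}$:

**(E)** $|v_t|>\theta_i$ for all $t\ge0$, and the expanding component of $u_Av$ is at least as long as its contracting component.

For suitable constants $L$ and $L'$, the pair $(x_\tau,v'_\tau)$ is an exit state whenever $\tau<\mathfrak t$. Indeed, whatever the later digits of $A$, the vector $g_\tau u_Av'$ has length $\gg L\theta_j$, while its contracting component has been $\ll\theta_j$ since time $\alpha$.

Let $0<\kappa<\gamma/2$. No implied constant below depends on $\kappa$. Call a pair of types $(i,j)$ *degenerate* if $i\ne j$ and $s_j=d-1$. This occurs only when $\min(m,n)=1$. For a marker $v$ of type $i$, define
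$$\Psi(x,v)=\Phi_i(x)+\sum_{j=1}^2w_j\sum_{\substack{v'\text{ of type }j,\ |v'|\le\theta_j\\ v'\ne\pm v\text{ if }j=i}}\Big(\frac{\theta_j}{|v'|}\Big)^{s_j}\omega_{ij}(v').$$
Here $\Phi_1=F_+\mathbf 1_{\lambda_2\le L'r}$ and $\Phi_2=F_-$. The factor $\omega_{ij}(v')$ is $\kappa(|v'|/\theta_j)^\kappa$ for degenerate pairs and $1$ otherwise. At an exit state of type 1 we have $\lambda_2\le L'r$, so $\Phi_1=F_+$ there.

For a fixed bounded bi-$K$-invariant set $O$, put $\Psi^+(x,v)=\sup_{h\in O}\Psi(hx,hv)$. This function is $K$-invariant.

**Lemma 8.** *For each fixed $C$,*
$$\theta_i^{-d}\int_X\ \sum_{v\text{ of type }i,\ |v|\le C\theta_i}\Psi^+(x,v)\,d\mu(x)\ll\frac{w_i}D.$$

*Proof.* Up to a constant factor, $\Psi^+$ is bounded by the expression for $\Psi$ with its cutoffs enlarged by a constant factor.

Since $F_+F_-=F^2$, Lemma 7 bounds the contribution of $\Phi_i$ by $\ll\theta_i^{-d}/w_i\asymp w_i/D$.

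Since $s_i<d$, the first formula in (T2) bounds the terms with $j=i$ by $\ll\theta_i^dw_i\ll w_i/D$.

If $j\ne i$, the integer $\langle v,v'\rangle$ is $O(\theta_1\theta_2)=O(1/D)$, so it vanishes. The second formula in (T2) gives a contribution
$$\ll w_j\theta_i^{-d}(\theta_1\theta_2)^{d-1}\int_0^Ca^{d-2-s_j}\omega_{ij}\,da.$$
The integral is $O(1)$; in the degenerate case it is $\int_0^C\kappa a^{\kappa-1}da$. For $i=1$ the contribution is $\ll D^{2-d/2}\le w_1/D$. For $i=2$ it is $\ll D\le w_2/D$. ∎

**Lemma 9.** *Let $v$ be a marker of type $j$ in $x$, let $T\ge0$ be an integer, and put $q=2^{-\gamma T}(\theta_j/|v|)^{s_j}$.*

*(a) $\mathbb P_x(|v_T|\le L'\theta_j)\ll q$.*

*(b) Let $\Omega$ be the event that $\theta_j\le|v_T|\le L'\theta_j$ and that, at some time $a\le T$, we have $x_a\in\mathcal T_j$ with $v_a$ a shortest type-$j$ marker. Then*
$$\mathbb E_x[\Psi(x_T,v_T);\Omega]\ll q\,w_j/D.$$

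*Proof.* Write $\theta=\theta_j$ and $s=s_j$. For a large constant $C$, let
$$\mathcal E=\{A:\|A\|\le C,\ |g_Tu_Av|\le C\theta\}.$$
By (2.3) and (5.3), its Lebesgue measure satisfies $|\mathcal E|\ll q$. This proves (a).

For each $A\in\Omega$, choose a time $a$ as in (b) and form the ball $B(A,2^{-a})$. By Vitali's covering lemma, there is a disjoint subfamily whose fivefold enlargements cover $\Omega$. It suffices to prove, for each ball $B$ in this subfamily, that
$$\int_{5B\cap\Omega}\Psi(x_T,v_T)\ll\frac{w_j}D\,|B\cap\mathcal E|.\tag{5.5}$$

Let $B=B(A,2^{-a})$. Put $(\hat x,\hat v)=g_au_A(x,v)$, $t=T-a$ and $\hat q=2^{-\gamma t}(\theta/|\hat v|)^s$. By (5.4), $F(\hat x)^2\asymp|\hat v|^{-d}$. Parametrize $5B$ by $A+2^{-a}Y$. Then (2.3), (2.2) and the invariance of $\mu$ give
$$\frac1{|B|}\int_{5B\cap\Omega}\Psi(x_T,v_T)\ll|\hat v|^{-d}\int_X\ \sum_{|w|\asymp\theta}\Psi^+(z,w)\,\mathbf 1_{|g_{-t}w|\le C|\hat v|}\,d\mu(z),$$
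where $w$ runs over the type-$j$ markers of $z$. Average over $K$. By (5.3), this replaces the indicator by $O(2^{-\gamma t}(|\hat v|/\theta)^{d-s})$. By Lemma 8, the right side is then $\ll\hat q\,w_j/D$.

It remains to show that $|B\cap\mathcal E|\gg\hat q|B|$. The map $Y\mapsto u_Y\hat v-\hat v$ is linear, has norm at most $|\hat v|$, and takes values in the $s$-dimensional expanding space. Since $|g_t\hat v|\ll\theta$, the matrix $A+2^{-a}Y$ lies in $\mathcal E$ whenever
$$\|Y\|\le1,\qquad|u_Y\hat v-\hat v|\le2^{-\gamma t/s}\theta .$$
These $Y$ have measure $\gg\min(1,\hat q)$. Finally $\hat q\ll1$, because $\theta\ll|g_t\hat v|\le2^{\gamma t/s}|\hat v|$. This proves (5.5). ∎

### 5.4. The renewal inequality

Put $\gamma'=\gamma-\kappa$.

**Lemma 10.** *There is a constant $C_1$, independent of $r$ and $\kappa$, such that for every exit state $(x,v)$ and every $N\ge0$,*
$$\mathbb E_x\big[2^{\gamma'\tau}\Psi(x_\tau,v'_\tau);\ \tau<\mathfrak t\big]\le\frac{C_1}{\kappa D}\Psi(x,v),\tag{5.6}$$
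$$2^{\gamma'N}\,\mathbb P_x(N<\tau,\ N<\mathfrak t)\le\frac{C_1}\kappa\Psi(x,v).\tag{5.7}$$
*For an arbitrary starting lattice $x$, both left sides are bounded by a finite number depending only on $x,r,\kappa$.*

*Proof.* Let $v$ have type $i$.

**Step 1: markers that become short later.** Let $G_\sigma$ be the event that $x_0,\dots,x_{\sigma-1}$ lie outside the tubes and satisfy $\lambda_1\le r$. For $\sigma\ge1$, let $n_j(\sigma)$ count the type-$j$ markers whose length is at most $\theta_j$ for the first time at time $\sigma$. We claim that
$$\sum_{\sigma\ge1}2^{\gamma\sigma}\,\mathbb E_x[w_jn_j(\sigma);G_\sigma]\ll\Phi_i(x)\qquad(j=1,2).\tag{5.8}$$

Suppose $j=1$. On $G_\sigma$, a marker counted by $n_1(\sigma)$ is independent of a shortest vector at time $\sigma-1$. So $\lambda_2(x_\sigma)\ll r$, and Lemma 7 gives $w_1n_1(\sigma)\ll F_-(x_\sigma)$. By Lemma 6, the sum is $\ll F_-(x)\le\Phi_i(x)$.

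Suppose $j=2$. Lemma 7 gives $w_2n_2(\sigma)\ll F_+(x_\sigma)$, so the sum is $\ll F_+(x)$. This settles the case $i=1$.

It remains to treat $i=j=2$. If $\lambda_2(x_\sigma^*)\le\theta_2$, the third bound of Lemma 7 gives $w_2n_2(\sigma)\ll F_-(x_\sigma)$, and these terms sum to $O(F_-(x))$.

Otherwise, a marker $v'$ counted by $n_2(\sigma)$ is the shortest dual vector at time $\sigma$. Then $y_{d-1}(x_t)\le C$ for some $0\le t\le\sigma$, where $C$ is a large constant. For if not, every step would preserve the shortest dual vector, giving $\lambda_1(x^*)=|v'|>\theta_2$. By (E) we have $v'\ne\pm v$, so $\lambda_2(x^*)\le L'\theta_2$. This forces $y_{d-1}(x)=O(1)$, a contradiction.

At such a time $t$ we have $F_+(x_t)\asymp F_-(x_t)$. Apply Lemma 6 to $F_+$ after time $t$, and to $F_-$ before it. The remaining terms sum to
$$\ll\sum_{t\ge0}2^{\gamma t}\,\mathbb E_x[F_-(x_t);G_t]\ll F_-(x).$$
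This proves (5.8).

**Step 2: proof of (5.6).** Let $v'$, of type $j$, be the marker selected at time $\alpha$. Let $\sigma\le\alpha$ be the first time at which its length is at most $\theta_j$. Then $G_\sigma$ holds. Condition at time $\sigma$, sum over all candidates for $v'$, and apply Lemma 9(b) with $T=\tau-\sigma$. Each candidate contributes
$$\ll2^{\gamma\sigma}\,\frac{w_j}D\Big(\frac{\theta_j}{|v'_\sigma|}\Big)^{s_j}\sum_T2^{-\kappa T},\tag{5.9}$$
where the sum runs over the possible durations. That sum is always $\ll1/\kappa$.

If $\sigma\ge1$, then $|v'_\sigma|\asymp\theta_j$. By (5.8), these candidates contribute $\ll\Phi_i(x)/(\kappa D)$ in total.

If $\sigma=0$, then $v'$ occurs in the sum defining $\Psi(x,v)$. For nondegenerate $(i,j)$, the quantity (5.9) is $\ll1/(\kappa D)$ times the corresponding term.

For degenerate $(i,j)$, the vectors $u_Av$ and $u_Av'$ are orthogonal. The expanding space of the first is a line, and this line is the contracting space of the second. By (E) and orthogonality, the expanding component of $u_Av'$ is at least as long as its contracting component. Hence $|v'_t|\asymp2^{t/d}|v'|$, and only durations
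$$T=d\log(\theta_j/|v'|)+O(1)$$
are possible. The sum in (5.9) is therefore $\ll(|v'|/\theta_j)^\kappa=\omega_{ij}(v')/\kappa$. Again (5.9) is $\ll1/(\kappa D)$ times the corresponding term of $\Psi$. This proves (5.6).

**Step 3: proof of (5.7).** The part of the event with $\alpha>N$ has probability $\ll2^{-\gamma N}F_-(x)$, by Lemma 6 and $F_-\ge1$.

If $\alpha\le N<\tau$, then $|v'_N|\le L\theta_j$. Condition at time $\sigma$ as before. A probability is at most 1, so the bound of Lemma 9(a) may be raised to the power $\gamma'/\gamma$. Since $s_j\ge\gamma$, each candidate has conditional probability
$$\ll2^{-\gamma'(N-\sigma)}(\theta_j/|v'_\sigma|)^{s_j-\kappa}.$$
Sum over the candidates, using (5.8) for $\sigma\ge1$ and the definition of $\Psi$ for $\sigma=0$. This gives (5.7).

For an arbitrary starting lattice, (5.8) holds with $F_+(x)$ on the right. There are only finitely many candidates with $\sigma=0$. The same estimates therefore give finite bounds, uniformly in $N$. ∎

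### 5.5. Conclusion

Choose $\kappa=2C_1/D=2C_1r^d$. Repeating the definition of $\tau$ gives stopping times $0=\tau_0<\tau_1<\cdots$, possibly infinite from some point on. Let $\Psi_p$ be the weight of the exit state at time $\tau_p$, and put
$$b_p=\mathbb E_x\big[2^{\gamma'\tau_p}\Psi_p;\ \tau_p<\mathfrak t\big].$$
By Lemma 10 and the strong Markov property, $b_1<\infty$ and $b_{p+1}\le b_p/2$.

Split the event $\{\mathfrak t>N\}$ according to the index $p$ with $\tau_p\le N<\tau_{p+1}$. By (5.7) and the last assertion of Lemma 10,
$$2^{\gamma'N}\,\mathbb P_x(\mathfrak t>N)\le C(x,r)+\frac{C_1}\kappa\sum_{p\ge1}b_p.$$
The right side is finite and independent of $N$. This proves (5.1), and with it Theorem 2(b). ∎
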